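\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\mS}{\mathbf{\Sigma}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Variance Reduced Center of Gravity:\\ Minimizing Any Convex Finite Sum with\\ $\cO(d(n+d)\log\frac1\eps)$ Scalar Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

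\begin{document}
\maketitle

\begin{abstract}
We determine how many values or directional derivatives of individual components are needed to minimize an average of $n$ Lipschitz convex functions of $d$ variables to accuracy $\eps$. Up to logarithmic factors, the answer is $d\min\{n+d,\eps^{-2}\}$ for all $n$ and $d$. At high accuracy, the best earlier bound was of order $nd^2$.

The upper bound comes from a new method, {\tt VRCG}, which combines variance reduction with the center of gravity method. It takes $\cO(d\log\frac1\eps)$ iterations, and an iteration reads $\cO(n+d)$ numbers on average instead of all $nd$ entries of the Jacobian. It requires no smoothness, strong convexity, sparsity or similarity of the components. As a consequence, $n$ workers with a broadcast channel can minimize the average of arbitrary convex losses with $\tilde\cO(d(n+d))$ bits of communication. This is optimal up to logarithms when $n\ge d$.
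\end{abstract}

\section{Introduction}

We study the finite-sum problem
\begin{equation}\label{eq:problem}
\min_{x\in\cX}\Big\{f(x)\eqdef\frac1n\sum_{i=1}^n f_i(x)\Big\},
\end{equation}
where both $n$ and the dimension $d$ may be large, and the objective may be arbitrarily ill-conditioned. Let $\B$ be the Euclidean unit ball in $\R^d$.

\begin{assumption}\label{as:main}
The set $\cX\subseteq\B$ is a known convex body. Each $f_i:\R^d\to\R$ is convex, and is $1$-Lipschitz on $2\B$.
\end{assumption}

We fix a minimizer $x^*$ and write $f^*=f(x^*)$. An \emph{$\eps$-solution} is a random point $\hat x\in\cX$ with $\E f(\hat x)-f^*\le\eps$. Throughout, $0<\eps\le\frac18$, $[t]_+=\max\{t,0\}$, $\|u\|_{\mS}^2=u^\top\mS u$, and a tilde hides factors polylogarithmic in $d/\eps$.

\paragraph{Scalar queries.} A \emph{value query} returns $f_i(x)$. A \emph{directional query} returns $\ip{g_i(x)}{s}$, where $g_i$ is a fixed measurable selection of subgradients of $f_i$. The algorithm chooses $i$, $x$ and $s$ adaptively. A directional query is a one-dimensional sketch of one column of the Jacobian $[g_1(x),\dots,g_n(x)]$. Reading the whole Jacobian takes $nd$ queries.

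\paragraph{Sketching with variance reduction.} Hanzely's thesis~\cite{thesis} develops methods that subsample the data and the parameters simultaneously. For smooth components and condition number $\kappa$, its methods {\tt ISEGA} and {\tt SAEGA} need $\cO(d(n+\kappa)\log\frac1\eps)$ partial derivatives. In particular, when $n\le\min\{d,\kappa\}$, each of $n$ workers can send a $1/n$ fraction of its gradient while the rate of gradient descent is preserved. These guarantees deteriorate polynomially with $\kappa$, as do those of accelerated methods~\cite{katyusha}. They say nothing about nonsmooth losses.

\paragraph{Cutting planes.} The center of gravity method~\cite{levin,newman} needs $\cO(d\log\frac1\eps)$ iterations whatever the conditioning. However, every iteration reads the whole Jacobian, for a total of $\cO(nd^2\log\frac1\eps)$ queries. Subsampling is difficult here. Near the solution the columns of the Jacobian nearly cancel, and one inaccurate cut can remove $x^*$. Plain minibatching resolves this only at a price of order $\eps^{-2}$ samples per iteration~\cite{gladin}. This leaves the following question.

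\begin{quote}\em
Can the savings of sketching and variance reduction be kept with no dependence on conditioning, and how many numbers must an algorithm read?
\end{quote}

\subsection{Related work}

For $n=1$, the complexity with value queries at high accuracy is $\tilde\Theta(d^2)$. Upper bounds are in~\cite{protasov,lsv}. The lower bound is due to Kerger~\cite{kerger} for deterministic algorithms and to Zhang et al.~\cite{zhang} for randomized ones. At low accuracy, $\cO(d/\eps^2)$ values suffice for every $n$~\cite{shamir}.

The closest result for finite sums is that of Dong et al.~\cite{dong}. If $f_i$ depends on only $d_i$ coordinates, they need $\tilde\cO(\sum_i d_i)$ subgradients, up to a further logarithm in $n$. For dense components this equals the cost of cutting planes. The study of communication complexity in convex optimization goes back to Tsitsiklis and Luo~\cite{tl}. Vempala, Wang and Woodruff~\cite{vww} treat linear systems, regression and linear programming. For general convex summands, Ghadiri et al.~\cite{ghadiri} use about $\sum_i d_i^2$ bits in the blackboard model, which is $nd^2$ for dense components. We know of no earlier bound below $nd^2$ for general components, in queries or in bits, whose dependence on $1/\eps$ is polylogarithmic.

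\section{Contributions}

Table~\ref{tab:main} compares our results with earlier bounds.

\begin{itemize}
\item {\bf A new method.} {\tt VRCG} finds an $\eps$-solution with $\cO(d(n+d)\log\frac1\eps)$ directional queries, or as many value queries, in expectation (Corollaries~\ref{cor:main} and~\ref{cor:values}). No logarithmic factor is hidden. This improves on cutting planes by a factor of $\min\{n,d\}$, with the same order of iterations.

\item {\bf Complexity in all regimes.} The scalar query complexity of~\eqref{eq:problem} on the ball is $\tilde\Theta(d\min\{n+d,\eps^{-2}\})$ (Theorem~\ref{thm:tight}). At high accuracy, a finite sum therefore costs about as much as reading one Jacobian plus minimizing one function.

\item {\bf Communication.} With $n$ workers and a broadcast channel, $\tilde\cO(d(n+d))$ bits suffice (Corollary~\ref{cor:bits}). For $n\ge d$ this is optimal up to logarithms, and the lower bound already holds for linear losses.

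\item {\bf Limitations.} We count queries and bits. The method also computes moments of log-concave distributions, and its constants are large, so we do not propose it as a practical solver. Its sketches use general directions rather than coordinates. For $n\ll d$, our bound on bits is not shown to be tight.
\end{itemize}

\begin{table}[t]
\centering\small
\begin{tabular}{|c|c|c|}
\hline
{\bf Method} & {\bf Setting} & {\bf Scalar queries}\\
\hline\hline
{\tt ISEGA}, {\tt SAEGA}~\cite{thesis} & smooth, strongly convex & $d(n+\kappa)\log\frac1\eps$\\
\hline
Katyusha~\cite{katyusha} & smooth, strongly convex & $d(n+\sqrt{n\kappa})\log\frac1\eps$\\
\hline
Zeroth-order {\tt SGD}~\cite{shamir} & Lipschitz & $d\eps^{-2}$\\
\hline
Center of gravity~\cite{levin,newman} & Lipschitz & $nd^2\log\frac1\eps$\\
\hline
{\tt VRCG} {\bf (this work)} & Lipschitz & $d(n+d)\log\frac1\eps$\\
\hline
Lower bound (Theorem~\ref{thm:tight}) & Lipschitz & $d\min\{n+d,\eps^{-2}\}/\log(2d)$\\
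\hline
\end{tabular}
\caption{Query complexities up to constant factors. A full component gradient counts as $d$ queries.}
\label{tab:main}
\end{table}

\section{The {\tt VRCG} algorithm}\label{sec:alg}

\subsection{Residuals as cutting planes}

As in {\tt SVRG}~\cite{svrg}, we keep an anchor $y$ and control variates $h_i=g_i(y)$, with average $h$. At the current point $x$, define
\[
r_0\eqdef h,\qquad r_i\eqdef\tfrac1n\big(g_i(x)-h_i\big)\quad(1\le i\le n).
\]
These vectors sum to a subgradient of $f$ at $x$. Without smoothness, the residuals $r_1,\dots,r_n$ need not be small, even if $x$ and $y$ are both close to $x^*$. Convexity nevertheless gives a \emph{one-sided} bound:
\begin{equation}\label{eq:idea}
\sum_{i=1}^n\big[\ip{r_i}{x^*-x}\big]_+\le\ip{h}{y-x^*}\qquad\text{for every }x\in\cX.
\end{equation}
If the anchor is good, each residual is thus nearly a valid cutting plane on its own.

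This gives two ways to make progress. If the residuals are large, a single sampled residual provides a useful cut. If they are small, a single sampled residual provides an accurate stochastic gradient, which leads to a better anchor. In both cases only one column of the Jacobian is read.

Since~\eqref{eq:idea} makes the cuts valid only on average, we apply them softly. We maintain a log-concave distribution $\pi$ on $\cX$ and multiply its density by $e^{-\ell}$ for a convex loss $\ell$, as in continuous exponential weights~\cite{hak}. The point $x$ is the mean of $\pi$. The size of $r_i$ is measured by $\|r_i\|_{\mS}$, where $\mS$ is the covariance of $\pi$, and is compared with a scale parameter $M$.

\subsection{Importance sampling from one number per component}

We would like to sample $i$ in proportion to $\|r_i\|_{\mS}$ without knowing these norms. The next lemma does this exactly. Its second part is the case of sample size one of rejective sampling~\cite{hajek}.

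\begin{lemma}\label{lem:sampling}
Fix $r_0,\dots,r_n$, $\mS\succ0$ and $M>0$, and put $t_i=\|r_i\|_{\mS}/M$. Draw independent $\zeta_i\sim N(0,\mS)$ and standard exponential variables $E_i,E_i'$. Let $s_i=\sqrt{2E_i}\,\zeta_i$ and
\[
S=\{i:\ |\ip{r_i}{s_i}|>ME_i'\}.
\]
Then the events $\{i\in S\}$ are independent and have probabilities $t_i/(1+t_i)$. With $q\eqdef\Prob(S=\emptyset)$,
\begin{equation}\label{eq:probs}
\Prob(S=\{i\})=qt_i,\qquad \Prob(i\in S)\le t_i.
\end{equation}
\end{lemma}

The common factor $q$ is unknown, but it does no harm. We refresh the anchor only when $S=\emptyset$, so the same factor multiplies both the gain from a gradient step and the cost of a refresh.

The resulting method, {\tt VRCG} (Variance Reduced Center of Gravity), is Algorithm~\ref{alg:vrcg}. Refreshing by a coin toss follows loopless {\tt SVRG}~\cite{hofmann,kovalev}. We write $g_i^k$ for the subgradient of $f_i$ at $x^k$, whether or not it is read.

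\begin{algorithm}[t]
\caption{{\tt VRCG}}\label{alg:vrcg}
\begin{algorithmic}[1]
\State {\bf Parameters:} integer $J\ge1$, stepsize $\eta=2^{-16}$
\State {\bf Initialization:} $\pi^0$ uniform on $\cX$; $M^0=1$; $y^0\in\cX$; subgradients $h_i^0$ of $f_i$ at $y^0$
\For{$k=0,1,2,\dots$}
\State If $M^k=2^{-J}$, stop and return $y^k$
\State Compute the mean $x^k$ and the covariance $\mS^k$ of $\pi^k$
\State Denote $r_0=h^k=\frac1n\sum_ih_i^k$ and $r_i=\frac1n(g_i^k-h_i^k)$ for $i\ge1$
\State Let $\sigma_0=-1$ if $\ip{h^k}{x^k-y^k}<0$, and $\sigma_0=1$ otherwise; let $\sigma_i=1$ for $i\ge1$
\State Draw $S^k$ as in Lemma~\ref{lem:sampling}, using $\mS^k$ and $M^k$ \Comment{$n$ queries}
\If{$S^k\ne\emptyset$}
\State Take $i=\min S^k$, read $r_i$, and set $u=r_i/\|r_i\|_{\mS^k}$ \Comment{at most $d$ queries}
\State $\ell^k(z)=\eta\,\mathbf 1\{|S^k|=1\}\ip{u}{z-x^k}+\frac\eta8\big[\sigma_i\ip{u}{z-x^k}\big]_+$
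\Else
\State $\ell^k\equiv0$
\EndIf
\State $\pi^{k+1}(dz)\propto e^{-\ell^k(z)}\pi^k(dz)$
\State Toss a coin that shows heads with probability $1/d$
\State If heads and $S^k=\emptyset$: $y^{k+1}=x^k$, $h_i^{k+1}=g_i^k$ for all $i$, $M^{k+1}=M^k/2$ \Comment{$nd$ queries}
\State If heads and $S^k\neq\emptyset$: $M^{k+1}=2M^k$
\State Variables that were not updated keep their values
\EndFor
\end{algorithmic}
\end{algorithm}

\section{Convergence theory}\label{sec:theory}

Set $\delta\eqdef2^{-J-12}$. To cover all our applications with one theorem, we allow inexact subgradients and inexact moments.

\begin{assumption}\label{as:inexact}
The following hold in every iteration.
\begin{itemize}
\item[(i)] The possibly random vectors $g_i^k$ satisfy $\|g_i^k\|\le2$ and
\begin{equation}\label{eq:subgrad}
f_i(z)\ge f_i(x^k)+\ip{g_i^k}{z-x^k}-\delta\qquad\text{for all }z\in\cX.
\end{equation}
The vectors $h_i^0$ satisfy the same conditions at $y^0$.
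\item[(ii)] We have $x^k\in\cX$, $\frac12\mS^k\preceq\mathrm{Cov}(\pi^k)\preceq\mS^k$, and $\|x^k-\mathrm{mean}(\pi^k)\|_{(\mS^k)^{-1}}\le2^{-9}$.
\end{itemize}
All these quantities are fixed before $S^k$ and the coin of iteration $k$ are drawn.
\end{assumption}

Exact subgradients and exact moments satisfy this assumption. Let $\cF_k$ be generated by the past together with $x^k$, $\mS^k$ and all the $g_i^k$. Write $g^k=\frac1n\sum_ig_i^k$. We measure the quality of the anchor, and of its possible replacement, by
\[
\Gamma^k\eqdef\ip{h^k}{y^k-x^*}+8\delta,\qquad \Gamma^k_+\eqdef\ip{g^k}{x^k-x^*}+8\delta.
\]
Let $\nu$ be the uniform distribution on $\cX_\delta\eqdef(1-\delta)x^*+\delta\cX$. Our first lemma is the precise form of~\eqref{eq:idea}.

\begin{lemma}\label{lem:onesided}
We have $\Gamma^k\ge f(y^k)-f^*+7\delta$. For every $z\in\cX_\delta$,
\[
\sum_{i=0}^n\big[\sigma_i\ip{r_i}{z-x^k}\big]_+\le2\Gamma^k,\qquad \ip{g^k}{x^k-z}\ge\Gamma_+^k-12\delta.
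\]
\end{lemma}

The second lemma replaces the volume decrease of the center of gravity method.

\begin{lemma}\label{lem:mass}
If $S^k\ne\emptyset$, then $\ln\int e^{-\ell^k}\,d\pi^k\le-\eta/128$.
\end{lemma}

Together they give the main result.

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{as:main} and~\ref{as:inexact} hold, and let $\tau$ be the iteration in which Algorithm~\ref{alg:vrcg} stops. Consider the Lyapunov function
\[
\Psi^k\eqdef\KL(\nu\,\|\,\pi^k)+\frac{\eta d}{2}\,\frac{\Gamma^k}{M^k}+\frac{\eta d}{256}\big(J+\log_2M^k\big).
\]
On the event $\{k<\tau\}$,
\[
\E[\Psi^{k+1}\mid\cF_k]\le\Psi^k-\frac{\eta}{512}.
\]
Consequently, $\E\tau\le2^{25}d(J+12)$ and $\E f(y^\tau)-f^*\le2^{17-J}(J+12)$.
\end{theorem}

Take $J=\lceil2\log_2\frac1\eps\rceil+24$, so that the error bound is at most $\eps$. Initialization costs $nd$ queries. Conditionally on the past, an iteration makes at most $2n+d$ queries in expectation, and reads at most $1+n/d$ full component subgradients in expectation. This gives the following corollary.

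\begin{corollary}\label{cor:main}
Under Assumption~\ref{as:main}, {\tt VRCG} finds an $\eps$-solution with
\[
\cO\Big(d(n+d)\log\frac1\eps\Big)
\]
directional queries in expectation. It takes $\cO(d\log\frac1\eps)$ iterations and reads $\cO((n+d)\log\frac1\eps)$ component subgradients in full, both in expectation.
\end{corollary}

\begin{remark}
The distribution $\pi^k$ is known explicitly, so computing its moments requires no queries. Assumption~\ref{as:inexact}(ii) asks only for constant accuracy, which is the kind of estimate that log-concave sampling algorithms provide~\cite{lv}.
\end{remark}

\section{Special cases}\label{sec:special}

\subsection{Function values}

Finite differences at a randomly perturbed point can replace directional queries. This device is used for a single function in~\cite{lsv}.

\begin{corollary}\label{cor:values}
Under Assumption~\ref{as:main}, an $\eps$-solution can be found with $\cO(d(n+d)\log\frac1\eps)$ value queries in expectation.
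\end{corollary}

\subsection{Distributed optimization}

Suppose that worker $i$ knows $f_i$. In the \emph{blackboard model}, the workers append bits to a public transcript. The transcript and shared randomness determine who speaks next, when to stop, and the output. With a parameter server, this model counts every worker-to-server message and one broadcast of it.

\begin{corollary}\label{cor:bits}
Under Assumption~\ref{as:main}, an $\eps$-solution can be found with $\cO(d(n+d)\log\frac1\eps\log\frac d\eps)$ bits and $\cO(d\log\frac1\eps)$ rounds in expectation.
\end{corollary}

Compared with the distributed center of gravity method at the same precision, only an $\cO(\frac1n+\frac1d)$ fraction of the communication remains. For $n\le d$, the $n$-fold saving of~\cite[Chapter 4]{thesis} therefore holds without any condition number.

\subsection{Smooth problems and regularizers}

\begin{corollary}\label{cor:smooth}
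\begin{itemize}
\item[(i)] Let each $f_i$ be convex and $L$-smooth on $\R^d$. Let $f$ be $\mu$-strongly convex, with unconstrained minimizer $x^*$, and put $\kappa=L/\mu$. Given $x^0$, a point with $\E\|\hat x-x^*\|^2\le\eps\|x^0-x^*\|^2$ can be found with $\cO(d(n+d)\log\frac\kappa\eps)$ directional queries in expectation.
\item[(ii)] Corollaries~\ref{cor:main}, \ref{cor:values} and~\ref{cor:bits} also hold for minimizing $f+\psi$, where $\psi$ is any known proper closed convex function with domain in $\B$.
\end{itemize}
\end{corollary}

\section{Lower bounds}\label{sec:lower}

Take $\cX=\B$. Let $Q(n,d,\eps)$ be the infimum of the worst-case expected number of queries, over all randomized algorithms that return an $\eps$-solution of every instance satisfying Assumption~\ref{as:main}. Define $B(n,d,\eps)$ in the same way for bits in the blackboard model. Computation is unrestricted.

\begin{theorem}\label{thm:tight}
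There are absolute constants $c,C>0$ such that the following holds for all $n,d\ge1$ and $0<\eps\le\frac18$. With value queries, directional queries, or both,
\[
c\,d\Big(\min\{n,\eps^{-2}\}+\frac{\min\{d,\eps^{-2}\}}{\ln(2d)}\Big)\le Q(n,d,\eps)\le C\,d\min\Big\{(n+d)\log\frac1\eps,\ \eps^{-2}\Big\}.
\]
Moreover, $B(n,d,\eps)\ge c\,d\min\{n,\eps^{-2}\}$. If $n\ge d$, then $B(n,d,\eps)=\tilde\Theta(d\min\{n,\eps^{-2}\})$.
\end{theorem}

The new ingredient in this theorem is the high-accuracy upper bound. The term $d\min\{n,\eps^{-2}\}$ is a mean estimation bound in the spirit of~\cite{duchi,bgmnw}. For value queries, the other term of the lower bound is due to Zhang et al.~\cite{zhang}; see also~\cite{kerger}. We give a short proof that covers directional queries as well.

\section{Conclusion}

Ill-conditioning does not force the costs of many data points and many parameters to multiply. The residuals of variance reduction are one-sided, so they can serve as cuts whenever they are too large to serve as gradient estimates. Three questions remain.

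\paragraph{Few workers.} Our query lower bound of order $d^2$ does not apply to arbitrary communication protocols. We do not know whether two workers need $\tilde\Omega(d^2)$ bits at inverse-polynomial accuracy.

\paragraph{Coordinate sketches.} Lemma~\ref{lem:sampling} uses dense directions adapted to $\mS^k$. Our results do not determine the complexity when only partial derivatives are available.

\paragraph{Cheaper iterations.} It would be useful to replace $\pi^k$ by an object that can be updated with $\tilde\cO(d^2)$ arithmetic operations.

\appendix

\section{Proofs for Sections~\ref{sec:alg} and~\ref{sec:theory}}

\subsection{Proof of Lemma~\ref{lem:sampling}}

The variable $\ip{r_i}{s_i}$ has the law of $\|r_i\|_{\mS}\sqrt{2E}\,N$, where $E$ is standard exponential and $N$ is an independent standard normal. The characteristic function of $\sqrt{2E}\,N$ is $\E e^{-Et^2}=1/(1+t^2)$. Hence it has the Laplace law, and its absolute value is standard exponential. For independent standard exponentials $E,E'$ we have $\Prob(t_iE>E')=t_i/(1+t_i)$, which proves the first claim. By independence,
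\[
\Prob(S=\{i\})=\frac{t_i}{1+t_i}\prod_{j\ne i}\frac1{1+t_j}=qt_i. \tag*{\qed}
\]

\subsection{Proof of Lemma~\ref{lem:onesided}}

We drop the superscript $k$. Each $h_i$ satisfies~\eqref{eq:subgrad} at $y$, because the anchor and the control variates are always updated together. Averaging these inequalities at the point $x^*$ gives $\Gamma\ge f(y)-f^*+7\delta\ge7\delta$.

Let $z\in\cX_\delta$. Then $\|z-x^*\|\le2\delta$, and so $f(z)\le f^*+2\delta\le f(y)+2\delta$. Since $\|h\|,\|g\|\le2$,
\begin{equation}\label{eq:slab}
\Gamma-12\delta\le\ip{h}{y-z}\le\Gamma-4\delta,\qquad \ip{g}{x-z}\ge\Gamma_+-12\delta.
\end{equation}
This proves the last claim of the lemma.

For $i\ge1$, add the two inequalities
\[
\ip{g_i}{z-x}\le f_i(z)-f_i(x)+\delta,\qquad \ip{h_i}{x-y}\le f_i(x)-f_i(y)+\delta,
\]
and subtract $\ip{h_i}{z-y}$ from both sides. We obtain
\[
n\ip{r_i}{z-x}\le f_i(z)-f_i(y)-\ip{h_i}{z-y}+2\delta.
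\]
The right-hand side is nonnegative by~\eqref{eq:subgrad} at $y$, so it also bounds the positive part of the left-hand side. Summing over $i$ and using~\eqref{eq:slab},
\[
\sum_{i=1}^n\big[\ip{r_i}{z-x}\big]_+\le f(z)-f(y)+\ip{h}{y-z}+2\delta\le\Gamma.
\]

For $i=0$, \eqref{eq:slab} and $\Gamma\ge7\delta$ give $|\ip{h}{z-y}|\le\Gamma$. By the choice of $\sigma_0$,
\[
\sigma_0\ip{h}{z-x}=\sigma_0\ip{h}{z-y}-|\ip{h}{x-y}|\le\Gamma. \tag*{\qed}
\]

\subsection{Proof of Lemma~\ref{lem:mass}}

We use two facts from~\cite[Section 5]{lv}. If $Y_0$ is a real log-concave random variable with mean $0$ and variance $1$, then its density is at most $1$, and $\Prob(|Y_0|>t)\le e^{1-t}$ for $t\ge0$. The first fact gives $\E|Y_0|\ge\int_0^{1/2}(1-2t)\,dt=\frac14$. Since $Y_0$ is centered, $\E[\pm Y_0]_+\ge\frac18$.

All losses are convex, so $\pi^k$ is log-concave. Let $X\sim\pi^k$ and $Y=\ip{u}{X-x^k}$. By Assumption~\ref{as:inexact}(ii) and $\|u\|_{\mS^k}=1$, we can write $Y=b+vY_0$, with $Y_0$ as above, $|b|\le2^{-9}$ and $2^{-1/2}\le v\le1$. Therefore
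\[
\E\,\ell^k(X)\ge-\eta|b|+\frac\eta8\Big(\frac v8-|b|\Big)\ge0.0088\,\eta.
\]
By the second fact, $|Y|$ is stochastically dominated by $1.002+E$, with $E$ standard exponential. Hence
\[
\E\,Y^2e^{|Y|/2}\le e^{0.501}\int_0^\infty(1.002+t)^2e^{-t/2}\,dt\le44.
\]
Now use $e^{-a}\le1-a+\frac12a^2e^{|a|}$ and $|\ell^k(X)|\le\frac98\eta|Y|\le\frac12|Y|$. We get
\[
\E\,e^{-\ell^k(X)}\le1-0.0088\,\eta+28\eta^2\le1-\frac\eta{128}.
\]
Taking logarithms finishes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Fix $k<\tau$. Write $\E_k$ for the expectation given $\cF_k$, and drop the superscript $k$. Let $q$ and $t_i$ be as in Lemma~\ref{lem:sampling}. Indices with $r_i=0$ never belong to $S$ and are omitted from the sums below. We bound the changes in the three terms of $\Psi$.

\paragraph{The relative entropy.} Since $\sum_{i=0}^nr_i=g$, the identity in~\eqref{eq:probs} gives
\[
\E_k\big[\mathbf 1\{|S|=1\}\,u\big]=\sum_iqt_i\frac{r_i}{\|r_i\|_{\mS}}=\frac qM\,g.
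\]
Index $i$ is selected with probability at most $t_i$. Hence, for $z\in\cX_\delta$, Lemma~\ref{lem:onesided} gives
\[
\E_k\ell(z)\le\frac{\eta q}{M}\ip{g}{z-x}+\frac{\eta}{8M}\sum_{i=0}^n\big[\sigma_i\ip{r_i}{z-x}\big]_+\le-\frac{\eta q}{M}(\Gamma_+-12\delta)+\frac{\eta\Gamma}{4M}.
\]
The update of $\pi$ satisfies
\[
\KL(\nu\,\|\,\pi^{k+1})-\KL(\nu\,\|\,\pi^k)=\int\ell\,d\nu+\ln\int e^{-\ell}\,d\pi^k.
\]
The last term is zero if $S=\emptyset$, and otherwise is bounded by Lemma~\ref{lem:mass}. Thus
\begin{equation}\label{eq:d1}
\E_k\KL(\nu\,\|\,\pi^{k+1})-\KL(\nu\,\|\,\pi^k)\le-\frac{\eta(1-q)}{128}-\frac{\eta q\Gamma_+}{M}+\frac{\eta\Gamma}{4M}+\frac{12\eta\delta}{M}.
\end{equation}

\paragraph{The anchor.} With probability $q/d$, the ratio $\Gamma/M$ becomes $2\Gamma_+/M$. With probability $(1-q)/d$, it is halved. Otherwise it is unchanged. Since $\Gamma\ge0$,
\begin{equation}\label{eq:d2}
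\frac{\eta d}2\,\E_k\Big[\frac{\Gamma^{k+1}}{M^{k+1}}-\frac\Gamma M\Big]=\frac{\eta}{2M}\Big(q(2\Gamma_+-\Gamma)-\frac{1-q}{2}\,\Gamma\Big)\le\frac{\eta q\Gamma_+}{M}-\frac{\eta\Gamma}{4M}.
\end{equation}

\paragraph{The scale.} The same two events give
\begin{equation}\label{eq:d3}
\frac{\eta d}{256}\,\E_k\big[\log_2M^{k+1}-\log_2M\big]=\frac{\eta(1-2q)}{256}.
\end{equation}

\paragraph{Combining the bounds.} Add \eqref{eq:d1}, \eqref{eq:d2} and~\eqref{eq:d3}. All terms involving $\Gamma$, $\Gamma_+$ or $q$ cancel. Before stopping we have $M\ge2^{1-J}=2^{13}\delta$, so
\[
\E_k\Psi^{k+1}-\Psi^k\le-\frac\eta{256}+\frac{12\eta\delta}{M}\le-\frac{\eta}{512}.
\]

The three terms of $\Psi^k$ are nonnegative for $k\le\tau$. Initially, $\KL(\nu\,\|\,\pi^0)=d(J+12)\ln2$, $\Gamma^0\le5$ and $M^0=1$. Hence $\Psi^0\le d(J+12)$. Summing the drift inequality yields
\[
\E\Psi^{\min\{k,\tau\}}+\frac{\eta}{512}\,\E\min\{k,\tau\}\le d(J+12)\qquad\text{for all }k.
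\]
Let $k\to\infty$. Monotone convergence gives the bound on $\E\tau$, and Fatou's lemma gives $\E\Psi^\tau\le d(J+12)$. Since $M^\tau=2^{-J}$,
\[
\E f(y^\tau)-f^*\le\E\Gamma^\tau\le\frac{2^{1-J}}{\eta d}\,\E\Psi^\tau\le2^{17-J}(J+12). \tag*{\qed}
\]

\section{Proofs for Section~\ref{sec:special}}

\subsection{Proof of Corollary~\ref{cor:values}}

Let $\rho=\delta/4$, and let $0<\theta\le\rho$ be chosen below. In iteration $k$, draw $w$ uniformly from $x^k+\rho\B$. Almost surely, each $f_i$ is differentiable at $w$. For a unit vector $v$, put
\[
D_i(v)\eqdef\frac{f_i(w+\theta v)-f_i(w)}{\theta}.
\]

\paragraph{Accuracy of the differences.} Let $v$ be independent of $w$. By convexity, almost surely
\[
0\le D_i(v)-\ip{\nabla f_i(w)}{v}\le\ip{\nabla f_i(w+\theta v)}{v}-\ip{\nabla f_i(w)}{v}.
\]
Two balls of radius $\rho$ whose centers are $\theta$ apart contain a common ball of radius $\rho-\theta/2$. So the laws of $w$ and $w+\theta v$ are within total variation $d\theta/(2\rho)$. Since $\|\nabla f_i\|\le1$ on both balls,
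\begin{equation}\label{eq:fd}
\E\big|D_i(v)-\ip{\nabla f_i(w)}{v}\big|\le d\theta/\rho.
\end{equation}
In particular, $\hat g_i\eqdef(D_i(e_1),\dots,D_i(e_d))$ satisfies $\E\|\hat g_i-\nabla f_i(w)\|\le d^2\theta/\rho$.

\paragraph{An ideal run.} Define $g_i^k=\hat g_i$ if $\|\hat g_i-\nabla f_i(w)\|\le\delta/4$, and $g_i^k=\nabla f_i(w)$ otherwise. The vector $\nabla f_i(w)$ satisfies~\eqref{eq:subgrad} with error $2\rho=\delta/2$. Changing it by a vector of norm at most $\delta/4$ adds at most $\delta/2$. Define $h_i^0$ in the same way at $y^0$. Then Assumption~\ref{as:inexact} holds, and Theorem~\ref{thm:main} applies to the run of {\tt VRCG} with these vectors.

\paragraph{The actual run.} The actual algorithm uses $\hat g_i$ whenever it reads a subgradient. When forming $S^k$, it uses $\|s_i\|D_i(s_i/\|s_i\|)$ in place of $\ip{g_i^k}{s_i}$. This takes at most two values per directional query.

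Couple the two runs through their random choices, and suppose they agree before iteration $k$. By Markov's inequality, $\Prob(g_i^k\ne\hat g_i)\le4d^2\theta/(\rho\delta)$. Next, $\E\|s_i\|^2=2\,\mathrm{tr}\,\mS^k\le4$, so by~\eqref{eq:fd} the two test statistics for index $i$ differ by at most $4d^2\theta/\rho$ in expectation. The threshold $M^kE_i'$ has density at most $1/\delta$. Hence the two tests disagree with probability at most $4d^2\theta/(\rho\delta)$. Altogether, the runs separate in a given iteration, or at initialization, with probability at most $32nd^2\theta/\delta^2$.

Stop both runs after $K=\lceil2^{25}d(J+12)/\eps\rceil$ iterations, returning the current anchor. The ideal run is affected with probability at most $\eps$. Choose $\theta$, inverse-polynomial in $n$, $d$ and $1/\eps$, so that the runs ever separate with probability at most $\eps/(Knd)$. The error is always at most $2$, so the actual run has expected error at most $5\eps$. It never makes more than $\cO(Knd)$ queries, so separation adds only $\cO(1)$ to the expected number of queries. Finally, replace $\eps$ by $\eps/5$. \qed

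\subsection{Proof of Corollary~\ref{cor:bits}}

Let $g_i^k$ and $h_i^0$ be subgradients rounded to the grid of spacing $\delta/(2\sqrt d)$. The rounding error has norm at most $\delta/4$, so Assumption~\ref{as:inexact}(i) holds. Each such vector takes $\cO(d\log\frac d\eps)$ bits.

Every worker can compute the state of the algorithm, including the exact moments of $\pi^k$, from the transcript and the shared randomness. In each iteration, worker $i$ writes one bit saying whether $i\in S^k$. The selected worker, if there is one, writes $g_i^k$. At initialization and at each refresh, all workers write their vectors. By the counts in Corollary~\ref{cor:main}, this amounts in expectation to $\cO(nd\log\frac1\eps)$ single bits and $\cO((n+d)\log\frac1\eps)$ vectors. Each iteration takes a constant number of rounds. \qed

\subsection{Proof of Corollary~\ref{cor:smooth}}

(i) Assume $x^0=0$, read the Jacobian there, and set $R=\|\nabla f(0)\|/\mu$. Then $\|x^*\|\le R\le\kappa\|x^*\|$. If $R=0$ we are done. Otherwise, the functions
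\[
\tilde f_i(x)=f_i(x)-\ip{\nabla f_i(0)-\nabla f(0)}{x}
\]
average to $f$ and are $3LR$-Lipschitz on $2R\B$. Apply Corollary~\ref{cor:main} to $x\mapsto\tilde f_i(Rx)/(3LR^2)$ on $\B$, with accuracy $\eps/(6\kappa^3)$, and scale the output by $R$. Strong convexity gives $\E\|\hat x-x^*\|^2\le\eps R^2/\kappa^2\le\eps\|x^*\|^2$.

(ii) The known function $\psi_1(x)=\min_z\{\psi(z)+\|x-z\|\}$ is convex, $1$-Lipschitz and at most $\psi$. If $x\in\B$ and $z$ attains this minimum, then $f(z)+\psi(z)\le f(x)+\psi_1(x)$. It therefore suffices to minimize the average of the functions $\frac12(f_i+\psi_1)$ over $\B$ to accuracy $\eps/2$, and to return the corresponding $z$. \qed

\section{Proof of Theorem~\ref{thm:tight}}

\subsection{Upper bounds}

The high-accuracy bounds are Corollaries~\ref{cor:main}, \ref{cor:values} and~\ref{cor:bits}. For the bound $\cO(d/\eps^2)$, draw a uniform index $i$ in every step.
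\begin{itemize}
\item With directional queries, run projected {\tt SGD} with the estimator $d\ip{g_i(x)}{s}s$, where $s$ is uniform on the unit sphere. It is unbiased and has second moment at most $d$.
\item With value queries, use Shamir's method~\cite{shamir}. It has expected regret $\cO(\sqrt{dT})$ over $T$ convex $1$-Lipschitz losses on $\B$, using two values of each loss. Average its iterates.
\item In the blackboard model, run projected {\tt SGD} with an unbiased rounding of $g_i(x)$ to $d^{-1/2}\mathbb Z^d$. The rounded vector has norm at most $2$ and takes $\cO(d)$ bits.
\end{itemize}

\subsection{A common step for the lower bounds}

Both hard instances are built from independent centered random vectors $a_1,\dots,a_k\in\R^d$, with average $\bar a$. We let every query return both a value and a directional derivative. Let $\Pi$ be the transcript together with all random seeds, and put $m_j=\E[a_j\mid\Pi]$.

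In each case below, the $a_j$ are conditionally independent given $\Pi$. For $j\ne l$ this gives $\E\ip{m_j}{m_l}=\E\ip{a_j}{a_l}=0$. The output $\hat x\in\B$ is a function of $\Pi$, so
\begin{equation}\label{eq:common}
\E\ip{\bar a}{\hat x}\ge-\frac1k\,\E\Big\|\sum_jm_j\Big\|\ge-\frac{\sqrt V}{k},\qquad\text{where } V\eqdef\sum_j\E\|m_j\|^2.
\end{equation}

\subsection{The term $d\min\{n,\eps^{-2}\}$}

Let $k=\min\{n,\lfloor1/(64\eps^2)\rfloor\}$, and let the $a_j$ be uniform on the unit sphere. For each $j$, set $\lfloor n/k\rfloor$ of the components equal to $\ip{a_j}{\cdot}$. Set the remaining components to zero. Then $f=\gamma\ip{\bar a}{\cdot}$ with $\gamma\ge\frac12$, and $f^*=-\gamma\|\bar a\|$.

The variable $Z=\|\sum_ja_j\|$ has $\E Z^2=k$ and $\E Z^4=k^2+2k(k-1)/d\le3k^2$. H\"older's inequality gives $\E Z\ge\sqrt{k/3}$. If $V\le k/12$, then~\eqref{eq:common} implies
\[
\E[f(\hat x)-f^*]\ge\frac{1}{2k}\Big(\sqrt{k/3}-\sqrt{k/12}\Big)>\frac1{8\sqrt k}\ge\eps.
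\]
So every correct algorithm has $V>k/12$. It remains to bound $V$ from above.

\paragraph{Queries.} A query makes at most two linear measurements of one $a_j$, which preserves conditional independence. Let $N_j$ be the dimension of the span of the measurement vectors applied to $a_j$. By rotation invariance, the part of $a_j$ orthogonal to this span is conditionally uniform on a sphere. So $m_j$ is the projection of $a_j$ onto the span.

Orthonormalize the measurement vectors in their order of appearance. For $l\le\lceil d/2\rceil$, the $l$th coefficient of $a_j$ has conditional second moment at most $1/(d-l+1)\le2/d$. The squares of the later coefficients sum to at most $\mathbf 1\{N_j>d/2\}\le2N_j/d$. Thus $\E\|m_j\|^2\le4\,\E N_j/d$. An algorithm with $Q$ expected queries has $V\le8Q/d$, and so $Q>kd/96$.

\paragraph{Bits.} For fixed seeds, the inputs that produce a given transcript form a product set. This gives conditional independence. The uniform law on the sphere satisfies $\E e^{\ip{v}{a_j}}\le e^{\|v\|^2/(2d)}$. The variational formula for relative entropy, applied with $v=d\,m_j$, shows that the posterior of $a_j$ has relative entropy at least $\frac d2\|m_j\|^2$ from its prior. Since the $a_j$ are independent,
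\[
\frac d2\,V\le\sum_jI(a_j;\Pi)\le I(a_1,\dots,a_k;\Pi)\le B,
\]
where $I$ is mutual information in nats and $B$ is the expected number of bits. Hence $B>kd/24$.

\subsection{The term $d\min\{d,\eps^{-2}\}/\ln(2d)$}

For $d$ below an absolute constant, this bound follows from the previous one. So assume that $d$ is large. Let $k=\min\{\lfloor d/16\rfloor,\lfloor1/(64\eps^2)\rfloor\}$, let the $a_j$ be standard Gaussian, and set every component equal to
\[
f(x)=\frac1{2\sqrt d}\max_{j\le k}\ip{a_j}{x}.
\]
In response to $(x,s)$, we reveal the smallest maximizing index $j$, together with $\ip{a_j}{x}$ and $\ip{a_j}{s}$. This determines the oracle's answer.

Let $\mathbf A$ be the $k\times d$ matrix with rows $a_j$. Its singular values lie within $\sqrt k+t$ of $\sqrt d$ with probability at least $1-2e^{-t^2/2}$~\cite{ds}. So, with probability at least $0.99$, they lie in $[\frac12\sqrt d,\frac32\sqrt d]$. Call this event $\mathcal G$. On $\mathcal G$, the function $f$ is $1$-Lipschitz. Also, the system $\mathbf Ax=-\frac12\sqrt{d/k}\,(1,\dots,1)^\top$ has a solution in $\B$, and hence $f^*\le-1/(4\sqrt k)$.

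Let $T=\lfloor kd/(2000\ln(2k))\rfloor$, which is at least $1$. Suppose that a correct algorithm makes at most $T/100$ queries in expectation on every valid instance. Run it on every $\mathbf A$ for exactly $T$ queries: pad it if it stops early, and output $0$ if it has not stopped. Let $\mathcal E$ be the event that $\mathcal G$ holds and the algorithm stops in time. Then $\Prob(\mathcal E)\ge0.98$.

\paragraph{Conditional independence.} Suppose that the rows are independent given the past, and that the next revealed index is $j$. First condition on $\ip{a_j}{x}$ and $\ip{a_j}{s}$, which involve only $a_j$. The event that $j$ is the smallest maximizer then imposes one separate inequality on each other row. Both steps preserve independence.

\paragraph{A bound on $V$.} Stack the vectors into $a,m\in\R^{kd}$. View $m/\|m\|$ as a measurable function of the transcript, equal to zero where it is undefined. For each fixed $\omega\in\{1,\dots,k\}^T$, consider a virtual run in which query $t$ is answered from row $\omega_t$, whether or not that row is maximal. Let $w^\omega$ be the value of $m/\|m\|$ on the virtual transcript.

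A virtual run makes $2T$ adaptive linear measurements of the standard Gaussian vector $a$. The quantity $\ip{a}{w^\omega}$ is one more such measurement. After orthonormalization, adaptive measurements of $a$ are independent standard normals. Since $\|w^\omega\|\le1$, the variable $\ip{a}{w^\omega}^2$ is stochastically dominated by $\chi^2_{2T+1}$. Using $\E e^{\chi^2_{2T+1}/4}=2^{T+1/2}$ and Jensen's inequality,
\[
\E\max_\omega\ip{a}{w^\omega}^2\le4\ln\big(k^T2^{T+1/2}\big)\le8T\ln(2k).
\]
The true run coincides with one of the virtual runs. By the Cauchy--Schwarz inequality,
\[
V=\E\ip{a}{m}\le\sqrt V\sqrt{8T\ln(2k)}.
\]
Therefore $V\le8T\ln(2k)\le kd/250$.

\paragraph{The error.} We have $f(\hat x)\ge\ip{\bar a}{\hat x}/(2\sqrt d)$ and $\E\|\bar a\|^2=d/k$. Combining these facts with~\eqref{eq:common},
\begin{align*}
\eps\ge\E\big[(f(\hat x)-f^*)\mathbf 1_{\mathcal E}\big]
&\ge\frac{0.98}{4\sqrt k}-\frac1{2\sqrt d}\Big(\frac{\sqrt V}{k}+\E\big[\|\bar a\|\mathbf 1_{\mathcal E^c}\big]\Big)\\
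&\ge\frac1{\sqrt k}\Big(0.245-\frac1{2\sqrt{250}}-\frac{\sqrt{0.02}}2\Big)>\frac1{8\sqrt k}\ge\eps.
\end{align*}
This is a contradiction. Hence $Q(n,d,\eps)\ge T/100$, which is the second term of the lower bound. Averaging the two lower bounds completes the proof. \qed

\end{document}
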